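\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PQE}{\mathrm{PQE}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\SP}{\#\mathrm{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\title{A Dichotomy for Unions of Conjunctive Queries\\ on Block-Independent Databases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

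\begin{abstract}
We classify the complexity of evaluating unions of conjunctive queries on block-independent disjoint (BID) probabilistic databases, in which facts with the same key exclude each other.

Dalvi and Suciu proved that on tuple-independent databases every such query is either tractable or $\SP$-hard. For BID databases, a dichotomy was known for conjunctive queries without self-joins. We prove it for all unions of conjunctive queries, with arbitrary self-joins, constants, arities and composite keys, and we show that the classification is decidable.

The hardness proof resembles a device from the model theory of semiring semantics: a structure is padded with fresh elements whose facts have very small non-zero values. We tune the original structure so that these weak facts have to be used, and so that the cheapest ways of using them are the perfect matchings of a given graph. This gives a single reduction for all hard queries and, as a special case, a short proof of the Dalvi--Suciu theorem. For the remaining queries, we show that key dependencies only need to be followed to a bounded depth. As an application, we obtain a dichotomy for equality-free existential sentences with unrestricted negation on three-valued probabilistic data.
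\end{abstract}

\section{Introduction}

\noindent{\bf Dichotomy theorems. }
The basic algorithmic problem on a probabilistic database is to compute the probability that a fixed query is true. It is best understood for \emph{tuple-independent} databases, where all facts are independent events. Here, Dalvi and Suciu~\cite{DS12} proved that every union of conjunctive queries (UCQ) is either computable in polynomial time or $\SP$-hard, and that one can decide which case applies. Kenig and Suciu~\cite{KS21} showed that the hard queries remain hard when all probabilities are $0$, $1/2$ or $1$. Amarilli and Ceylan~\cite{AC22} extended the dichotomy to all homomorphism-closed queries over binary vocabularies, and there are dichotomies for certain fragments with negation~\cite{FO16,GVS14}. All of these results concern independent facts.

\medskip\noindent{\bf Block-independent databases. }
Independent facts cannot express that a person has at most one date of birth, to be chosen among several candidates. The standard model for such alternatives is that of \emph{block-independent disjoint} (BID) databases, see~\cite{SORK11}. Each relation has a key, the facts with a common key form a block of mutually exclusive events, and different blocks are independent.

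For conjunctive queries \emph{without self-joins}, a dichotomy on BID databases was established by Dalvi, R\'e and Suciu~\cite{DS07,DRS11}. Maslowski and Wijsen studied the related problem of counting repairs, where each block carries the uniform distribution and must contribute a fact. They obtained dichotomies for conjunctive queries without self-joins~\cite{MW13}, and with self-joins when every key is a single attribute~\cite{MW14}. A different problem on BID databases, the computation of class probabilities, has recently been shown to be hard~\cite{KKP26}. The natural common generalisation of~\cite{DS12} and~\cite{DS07,DRS11} has, to our knowledge, remained open: \emph{Is every UCQ either tractable or $\SP$-hard on BID databases?}

\medskip\noindent{\bf Padding with weak values. }
Our approach has a parallel in a different area. Brinke, Dawar, Gr\"adel and Pago~\cite{BDGP26} prove that the extension preservation theorem, which fails on finite Boolean structures, holds on finite interpretations over the Viterbi semiring and over all non-Boolean lattices. Their main device is to add fresh elements to an interpretation, and to give the new facts a value that is non-zero, but so small that no optimal evaluation can afford it. In the Viterbi case, this reveals that every universal subformula of an extension-preserved sentence can be replaced by $\top$ or by $\bot$ on large universes.

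We use a similar device for counting. The new facts get weights that are multiples of powers of a formal variable $\eps$, and the role of optimal evaluations is played by the terms of lowest order in $\eps$. In~\cite{BDGP26}, the original interpretation has a non-zero value, so the weak facts are never used. We arrange instead that each part of the original structure has value \emph{zero}. Every part is then forced to use weak facts, and the cheapest ways of doing so are perfect matchings.

\medskip\noindent{\bf Our contributions. }
We answer the question above positively.

\begin{itemize}
\item For every UCQ, probabilistic evaluation on BID databases is in $\FP$ or $\SP$-hard, according to a decidable criterion (Theorem~\ref{thm:main}). There are no restrictions on self-joins, constants, arities or keys, and the result extends to Boolean combinations of UCQs.

\item All hard cases are covered by one reduction (Section~\ref{sec:hard}). It is the only place in the proof where an outside result is needed, namely the hardness of counting perfect matchings. In particular, we do not rely on the long hardness proof of~\cite{DS12}, and we recover that dichotomy as a special case.

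\item Keys cause a difficulty that has no tuple-independent counterpart. Conditioning on a block introduces new constants, which in turn are keys of further blocks. We prove that this process can be stopped at a depth that depends only on the query (Lemma~\ref{lem:cut}).

\item If atoms may take a third truth value, we obtain a dichotomy for all equality-free first-order sentences that are preserved under extensions, in particular for equality-free existential sentences with arbitrary negation (Corollary~\ref{cor:three}).
\end{itemize}

The elementary steps of our algorithm are variants of known rules: M\"obius inversion and independent projection on a separator~\cite{DS12}, and disjoint projection~\cite{DS07}. What is new is that boundedly many of these steps suffice, and that the query is hard whenever they fail.

\section{Queries on Block-Independent Databases}\label{sec:prelim}

We fix a countably infinite set of \emph{elements} and a finite relational vocabulary. The positions of each relation symbol are divided into key positions and value positions, and either kind may be absent. We write facts as $R(\bar a;\bar b)$ and call the entries of $\bar a$ the \emph{key elements}. The \emph{block} of $R(\bar a;\bar b)$ is the set of all facts $R(\bar a;\bar b')$. A set of facts is \emph{consistent} if it contains at most one fact from each block, and a \emph{world} is a finite consistent set of facts.

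\begin{definition}[BID databases]
A \emph{BID database} $D$ is a finite set of facts $\alpha$ with rational numbers $p(\alpha)\ge 0$ whose sum is at most $1$ in each block. It defines a random world: independently for each block, the fact $\alpha$ is chosen with probability $p(\alpha)$, and no fact is chosen with the remaining probability. For a function $g$ from worlds to $\Q$, the problem $\PQE(g)$ is to compute the expectation $\Ex_D[g]$, given $D$.
\end{definition}

We identify a Boolean query with its $0/1$-valued indicator function. Tuple-independent databases are the special case without value positions. We write $\le$ for polynomial-time Turing reducibility, and hardness always refers to these reductions.

\paragraph*{Patterns over a set of constants}
The set of constants will grow during the evaluation, so we define our notions relative to a finite set $C$ of elements. Elements outside $C$ are \emph{free}. A fact or a block is \emph{loose} if it has a free key element, and \emph{pinned} otherwise. There are only finitely many pinned blocks. A set of facts is loose if all its facts are loose, and pinned otherwise.

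Two facts are adjacent if they share a free element, in any positions. This defines \emph{connected} sets of facts and \emph{components}. We write $C$-loose, $C$-component and so on when $C$ is not clear from the context.

\begin{definition}[Patterns and queries]
A \emph{$C$-map} on a set $F$ of facts is a map $\rho$ on its elements that fixes those in $C$, sends free elements to free elements, and is injective on the elements of each single fact. We call $\rho F$ a \emph{$C$-image} of $F$. For a world $W$, let $[F](W)$ be $1$ if $W$ contains a $C$-image of $F$, and $0$ otherwise.

A \emph{pattern} is a non-empty connected world. A \emph{query over $C$} is given by patterns $F_1,\dots,F_m$ and a function $\Phi\colon\{0,1\}^m\to\Q$. It denotes the function
\[
g(W)=\Phi\bigl([F_1](W),\dots,[F_m](W)\bigr).
\]
\end{definition}

Compositions of $C$-maps are $C$-maps. They preserve connectedness, and they send loose facts to loose facts and pinned facts to pinned facts. For $C'\supseteq C$, every $C'$-map is a $C$-map.

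\begin{lemma}\label{lem:basic}
The following hold, and the translations in (1) and (2) are effective.
\begin{enumerate}[(1)]
\item A Boolean combination of UCQs with constants in $C$ is a query over $C$.
\item A query over $C$ is also a query over each finite $C'\supseteq C$, with patterns that are no larger.
\item If the worlds $U$ and $W$ share no free element and $U$ is loose, then $U\cup W$ is a world, and $[F](U\cup W)=\max([F](U),[F](W))$ for every pattern $F$.
\item It is decidable whether a query is zero on all worlds.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Up to permutations fixing $C$, a conjunctive query has finitely many consistent homomorphic images $F^*$. It holds in $W$ if, and only if, for one of these, every component of $F^*$ has a $C$-image in $W$. Indeed, the maps on the components combine, because different components share no free element.

(2) In the same way, $W$ contains a $C$-image of $F$ if, and only if, there is a consistent $C$-image $F^*$ of $F$ all of whose $C'$-components have $C'$-images in $W$. There are finitely many $F^*$ up to permutations fixing $C'$.

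(3) Each fact of $U$ has a key element that does not occur in $W$, so $U\cup W$ is consistent. A connected subset of $U\cup W$ lies in $U$ or in $W$.

(4) Keep in $W$ just one image of each pattern that has an image in $W$. This does not change any $[F_i](W)$. So it suffices to test worlds with at most $\sum_i|F_i|$ facts.
\end{proof}

\section{Failure of the Tuple-Independent Classification}\label{sec:examples}

Adding a key can change the complexity of a query in either direction. We use the following theorem throughout.

\begin{theorem}[\cite{DL92}]\label{thm:DL}
Counting the perfect matchings of a $3$-regular bipartite graph is $\SP$-hard.
\end{theorem}

\begin{lemma}
The query $\exists x\exists y\,(Rxy\wedge Ryx)$ is tractable on tuple-independent databases. It is $\SP$-hard if the first position of $R$ is its key.
\end{lemma}

\begin{proof}
Without the key, the events $Rab\wedge Rba$ are independent for different sets $\{a,b\}$. With the key, take a $3$-regular graph and give both orientations of each edge probability $p\le 1/3$. The events of disjoint edges are independent, and those of adjacent edges exclude each other. By inclusion--exclusion, the query fails with probability $\sum_M(-p^2)^{|M|}$, where $M$ ranges over all matchings. Interpolation in $p$ yields the number of perfect matchings.
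\end{proof}

In the other direction, let $c$ be a constant. The query $\exists x\exists y\,(Rcx\wedge Sxy\wedge Ty)$ is a standard hard query on tuple-independent databases~\cite{DS12}. If the first position of $R$ is made its key, we can condition on the outcome $R(c;a)$ of a single block. What remains is $\exists y\,(Say\wedge Ty)$, a disjunction of independent events.

So an algorithm has to condition on pinned blocks and to treat their values as new constants. In the presence of self-joins, it cannot do so exhaustively. Consider
\[
\exists y\,\bigl(R(c;y)\wedge Ty\bigr)\ \vee\ \exists x\exists y\,\bigl(R(x;y)\wedge S(x;y)\bigr).
\]
After conditioning on $R(c;a)$, the block $R(a;\cdot)$ is pinned, and it matters for the second disjunct. Continuing in this way would enumerate all paths from $c$. In this example, one can simply stop after the first step. In general, however, the disjuncts may interact so that the blocks of a newly named element become dependent on the rest of the database. We have to show that this cannot go on for long.

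\section{The Dichotomy Theorem}\label{sec:dichotomy}

\begin{theorem}\label{thm:main}
Let $q$ be a Boolean combination of UCQs, possibly with constants, over a vocabulary with arbitrary keys. If $q$ is safe in the sense of Definition~\ref{def:safe}, then $\PQE(q)$ is in $\FP$. Otherwise, $\PQE(q)$ is $\SP$-hard. Safety is decidable.
\end{theorem}

The proof has four steps.
\begin{enumerate}[(1)]
\item By padding, write a query as a sum of \emph{normal} queries, in which every loose pattern is either forbidden or irrelevant.
\item Call a normal query \emph{anchored} if blocks that are tied together by forbidden patterns always share a free key element.
\item Show, by padding with weak values, that a normal query which is not anchored is hard.
\item Show that if only anchored queries arise, then boundedly many rounds of conditioning break the database into independent parts with fewer free key elements.
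\end{enumerate}
We carry out the first two steps in this section. The other two are the subject of Sections~\ref{sec:hard} and~\ref{sec:easy}.

\subsection{Normal Forms by Padding}

\begin{definition}[Normal queries]
A \emph{prohibition} over $C$ is a function $\chi=\prod_{P\in\mathcal P}(1-[P])$, where $\mathcal P$ is a finite set of loose patterns. A \emph{circuit} of $\chi$ is an inclusion-minimal world $W$ with $\chi(W)=0$. A query is \emph{normal} if it is not identically zero and is given as a product $\chi\cdot h$, where $\chi$ is a prohibition whose patterns are circuits, and all patterns of $h$ are pinned.
\end{definition}

Every circuit is a $C$-image of some $P\in\mathcal P$, so it is a loose pattern and has at most $|P|$ facts. Replacing $\mathcal P$ by representatives of the circuits, up to permutations fixing $C$, does not change $\chi$.

The next lemma plays the role of M\"obius inversion in~\cite{DS12}. It also shows that no summand is harder than the sum, in the spirit of complexity monotonicity for homomorphism counts~\cite{CDM17}.

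\begin{lemma}[Splitting]\label{lem:split}
Every query $g$ over $C$ can effectively be written as a finite sum of normal queries $g'$ over $C$ with $\PQE(g')\le\PQE(g)$. Each pattern of $g'$ is a $C$-image of a pattern of $g$.
\end{lemma}

\begin{proof}
Let $g=\Phi([F_1],\dots,[F_m])$, where $F_1,\dots,F_l$ are loose and the other patterns are pinned. For $j\le l$, define the padding operator $\pi_j$ by
\[
(\pi_jg)(W)=g(W\cup F_j'),
\]
where $F_j'$ is a copy of $F_j$ with fresh free elements. Adding such a copy to a database, with probability $1$ for each of its facts, shows that $\PQE(\pi_jg)\le\PQE(g)$.

By Lemma~\ref{lem:basic}(3), $\pi_j$ acts on $\Phi$ by overwriting with $1$ all arguments $i$ such that $[F_i](F_j)=1$. These include the argument $j$. In particular, the operators $\pi_j$ commute. For $I\subseteq\{1,\dots,l\}$, put
\[
g_I=\prod_{j\in I}(\mathrm{id}-\pi_j)\prod_{j\le l,\ j\notin I}\pi_j\ g .
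\]
Then $g=\sum_I g_I$ and $\PQE(g_I)\le\PQE(g)$. Let $\Phi_I$ be the function obtained by applying the same operators to $\Phi$. It ignores the arguments $j\le l$ outside $I$.

If $[F_j](W)=1$ for some $j\in I$, then all arguments overwritten by $\pi_j$ are already $1$ at $W$, and hence $g_I(W)=0$. Otherwise, all arguments in $I$ are $0$. Therefore $g_I=\prod_{j\in I}(1-[F_j])\cdot h$, where $h$ arises from $\Phi_I$ by setting the first $l$ arguments to $0$. It remains to replace the patterns of the prohibition by circuits, and to discard the summands that are zero, using Lemma~\ref{lem:basic}(4).
\end{proof}

\begin{lemma}[Extraction]\label{lem:extract}
If $g=\chi\cdot h$ is normal, then $\PQE(\chi)\le\PQE(g)$.
\end{lemma}

\begin{proof}
Fix a world $W_0$ with $g(W_0)\ne0$. Given $D$, delete its pinned facts, which $\chi$ ignores, and rename its free elements so that they do not occur in $W_0$. Let $D'$ be obtained by adding the facts of $W_0$ with probability $1$. Every world $U\subseteq D$ is loose, so it contains no image of a pinned pattern. By Lemma~\ref{lem:basic}(3), $g(W_0\cup U)=g(W_0)\chi(U)$. Thus $\Ex_{D'}[g]=g(W_0)\,\Ex_D[\chi]$.
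\end{proof}

\subsection{Conditioning on Pinned Blocks}

Let $g$ be a query over $C$. An \emph{outcome} is a world $O$ all of whose facts are pinned. We write $W^\circ$ for the set of $C$-loose facts in $W$, and put
\[
g^O(W)=g(O\cup W^\circ).
\]
If $\Pr_D(O)$ is the probability that the pinned part of the random world is $O$, then
\begin{equation}\label{eq:condition}
\Ex_D[g]=\sum_{O\subseteq D}\Pr\nolimits_D(O)\cdot\Ex_{D^\circ}[g^O].
\end{equation}
For fixed $|C|$, this sum has polynomially many terms. Let $\Gamma(g)$ denote the family of all $C$-images of the patterns of $g$, whether consistent or not.

\begin{lemma}[Conditioning]\label{lem:condition}
Let $C'$ consist of $C$ and the elements of $O$. Then $\PQE(g^O)\le\PQE(g)$, and $g^O$ can effectively be written as a query over $C'$ such that every member of $\Gamma(g^O)$ is a $C$-loose subset of a member of $\Gamma(g)$.
\end{lemma}

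\begin{proof}
For the reduction, replace the pinned part of the database by $O$, with probability $1$ for each fact.

Let $F$ be a pattern of $g$. Consider the consistent $C$-images $F^*$ of $F$ whose $C$-pinned facts all belong to $O$. The world $O\cup W^\circ$ contains a $C$-image of $F$ if, and only if, for one such $F^*$, every $C'$-component of $(F^*)^\circ$ has a $C'$-image in $W$. We take these components as the patterns of $g^O$. There are finitely many up to permutations fixing $C'$.

Let $F'$ be such a component and $\rho$ a $C'$-map on $F'$. The $C'$-free elements of $F'$ occur in no other fact of $F^*$. So $\rho$ extends, by the identity, to a $C'$-map on $F^*$. Hence $\rho F'$ is a $C$-loose subset of $\rho F^*\in\Gamma(g)$.
\end{proof}

\subsection{Anchors and Safe Queries}

\begin{definition}[Anchors]
Let $\chi$ be a prohibition over $C$. Its \emph{classes} are the classes of the least equivalence relation on loose blocks that relates any two blocks which meet a common circuit. The \emph{anchor} $a(B)$ of a loose block $B$ is the set of free elements that are key elements of all blocks in its class. We call $\chi$, and any normal query $\chi\cdot h$, \emph{anchored} if all anchors are non-empty.
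\end{definition}

\begin{lemma}\label{lem:anchor}
It is decidable whether a normal query $g$ is anchored. Further, for every loose $E\in\Gamma(g)$, all blocks that meet $E$ have the same anchor.
\end{lemma}

\begin{proof}
The map $a$ is equivariant, that is, $a(\sigma B)=\sigma a(B)$ for all permutations $\sigma$ fixing $C$. Consequently, $g$ is anchored if, and only if, there is an equivariant choice of a non-empty set of free key elements for each loose block that is constant on the blocks of each circuit. There are finitely many orbits of blocks and of circuits, so this is a finite test.

A loose member of $\Gamma(g)$ has the form $\rho P$ for a circuit $P$ and a $C$-map $\rho$. On each fact of $P$, the map $\rho$ agrees with a permutation fixing $C$. Thus $a(\rho B)=\rho\, a(B)$ for every block $B$ that meets $P$, and this set does not depend on $B$.
\end{proof}

From now on, let $q$ be a query over $C$. Let $k\ge2$ bound the number of facts in its patterns, and let $r$ be the largest number of key positions of a relation symbol. A \emph{derivation} from $q$ is a sequence of steps of the following kinds:
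\begin{itemize}
\item \emph{splitting}: pass from $g$ to one of the normal summands of Lemma~\ref{lem:split};
\item \emph{conditioning}: pass from $g$ to $g^O$, with the enlarged set of constants;
\item \emph{projecting}: pass from a normal query $\chi\cdot h$ to $\chi$, with one free element added to the constants by Lemma~\ref{lem:basic}(2).
\end{itemize}
Every derived query $g$ has patterns with at most $k$ facts and satisfies $\PQE(g)\le\PQE(q)$. Define
\[
N_0=1\qquad\text{and}\qquad N_w=k+w\,N_{w-1}\quad\text{for }w\ge1.
\]

\begin{definition}[Safety]\label{def:safe}
The query $q$ is \emph{safe} if every normal query that can be derived from it in at most $r(2N_r+2)$ steps is anchored.
\end{definition}

Up to renaming elements, each step has finitely many possible results, and these can be computed. So safety is decidable. If $q$ is not safe, then by Lemma~\ref{lem:extract} there is a prohibition $\chi$ that is not anchored and has $\PQE(\chi)\le\PQE(q)$. Theorem~\ref{thm:main} therefore follows from the next two propositions.

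\begin{proposition}\label{prop:hard}
If a prohibition $\chi$ is not anchored, then $\PQE(\chi)$ is $\SP$-hard.
\end{proposition}

\begin{proposition}\label{prop:easy}
If $q$ is safe, then $\PQE(q)$ is in $\FP$.
\end{proposition}

\section{Proof of Hardness for Queries without Anchors}\label{sec:hard}

Fix a prohibition $\chi$ over $C$ that is not anchored, and let $k\ge2$ bound the size of its circuits. All facts in this section are loose.

\subsection{Linked Sets and Their Polynomials}

A finite set $X$ of facts is \emph{good} if it is consistent and $\chi(X)=1$. The empty set is good, and so is every subset of a good set. An \emph{obstruction} is a minimal set that is not good. The obstructions are the circuits, together with the pairs of distinct facts from one block that are both good as singletons. So every obstruction is connected and has at most $k$ facts.

For a finite set $K$ of facts and variables $x=(x_\alpha)_{\alpha\in K}$, let
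\[
Z_K(x)=\sum_{X\subseteq K\text{ good}}x^X,\qquad\text{where }x^X=\prod_{\alpha\in X}x_\alpha .
\]

\begin{lemma}\label{lem:oracle}
Given $K$ and arbitrary rational weights $x$, one can compute $Z_K(x)$ in polynomial time with an oracle for $\PQE(\chi)$.
\end{lemma}

\begin{proof}
First let all weights be positive. For each block $B$, put $t_B=1+\sum_{\alpha\in B\cap K}x_\alpha$, and give $\alpha\in B\cap K$ the probability $x_\alpha/t_B$. For this database $D$, we have $Z_K(x)=\Ex_D[\chi]\cdot\prod_Bt_B$. In general, add a number $t$ to all weights. The result is a polynomial in $t$ of degree at most $|K|$. We evaluate it at $|K|+1$ sufficiently large integers and interpolate its value at $0$.
\end{proof}

We call $K$ \emph{linked} if $|K|\ge2$ and the obstructions contained in $K$ form a connected hypergraph on $K$. Each fact of a linked set is good as a singleton, since it lies in an obstruction with at least two facts. The union of two intersecting linked sets is linked.

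\begin{lemma}\label{lem:irreducible}
If $K$ is linked, then $Z_K$ is irreducible over $\Q$ and has degree $1$ in each variable.
\end{lemma}

\begin{proof}
The degrees are $1$ because all singletons are good. A proper factorisation of $Z_K$ would therefore divide the variables between the two factors, giving a partition $K=K_1\cup K_2$ into non-empty sets. As $Z_K$ has constant term $1$, the factors would be $Z_{K_1}$ and $Z_{K_2}$ up to scaling. Hence $X\subseteq K$ would be good whenever $X\cap K_1$ and $X\cap K_2$ are good. This fails for an obstruction that meets both parts.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $K$ be linked and $\beta\in K$. Let $Q_1,Q_2,Q_3$ be non-zero multilinear rational polynomials in the variables of $K$, with constant term $0$. Then there is a rational point $\xi$ at which $Z_K$ vanishes, but none of $\partial Z_K/\partial x_\beta$, $Q_1$, $Q_2$, $Q_3$ does.
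\end{lemma}

\begin{proof}
Write $Z_K=A+x_\beta B$ and $Q_i=A_i+x_\beta B_i$, where $A,B,A_i,B_i$ do not involve $x_\beta$. Then $B\ne0$. Suppose that the polynomial
\[
A_iB-AB_i=Q_iB-Z_KB_i
\]
is zero. Since $Z_K$ is irreducible and does not divide $B$, it divides $Q_i$. By comparing degrees, $Q_i$ is a scalar multiple of $Z_K$, and by comparing constant terms, $Q_i=0$. This is a contradiction.

So we can choose rational values for the variables other than $x_\beta$ at which $B$ and all $A_iB-AB_i$ are non-zero. Setting $x_\beta=-A/B$ gives the required point.
\end{proof}

The next lemma is the only place where we use that $\chi$ is not anchored.

\begin{lemma}\label{lem:link}
There are a linked set $\Lambda$, a fact $\alpha\in\Lambda$ and a permutation $\sigma$ fixing $C$ such that $\sigma\alpha\in\Lambda$, and $\alpha$ and $\sigma\alpha$ share no free element.
\end{lemma}

\begin{proof}
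Let $\cK$ be a class with empty anchor. It contains at least two blocks, because every loose block has a free key element. Let $Y$ be the set of those facts in the blocks of $\cK$ that are good as singletons. A circuit that meets two blocks of $\cK$ is contained in $Y$, and two distinct facts of $Y$ in one block form an obstruction. So $Y$ is non-empty, and any two distinct facts of $Y$ lie in a finite linked set.

Take $\alpha\in Y$, with free elements $a_1,\dots,a_t$. For each $j$, there is a block $B_j\in\cK$ of which $a_j$ is not a key element. Choose distinct free elements $b_1,\dots,b_t$ that occur neither in $\alpha$ nor in the keys of these blocks. The transposition $(a_j\,b_j)$ permutes the classes and fixes $B_j$, so it maps $\cK$ and $Y$ onto themselves. Let $\sigma$ be the product of these transpositions. Then $\sigma\alpha\in Y$, and its free elements are $b_1,\dots,b_t$.
\end{proof}

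\subsection{Junctions and Wires}

Let $\cG=(V,E)$ be a $3$-regular bipartite graph with $n$ left and $n$ right vertices. By K\H{o}nig's theorem, it has a proper edge colouring with colours $1,2,3$, which can be found in polynomial time. Replace each edge by a directed path with $3k$ arcs from its left to its right end.

Let $A$ be the set of free elements of $\alpha$. For each node $z$ of the subdivided graph, take a fresh copy $A_z=\{a_z\mid a\in A\}$. For each arc $(z,z')$, take the copy of $\Lambda$ in which each $a\in A$ becomes $a_z$, each $\sigma a$ becomes $a_{z'}$, and all other free elements are fresh. We call this copy the \emph{segment} of the arc. All segments at a node $z$ contain the same copy of $\alpha$, so the union of the segments of a connected set of arcs is linked. Segments of arcs without a common node share no free element, and hence no fact.

Let $K$ be the union of all segments. The \emph{junction} $J_v$ of $v\in V$ is the union of the segments on the $k$ arcs closest to $v$ on each of its three paths. The \emph{wire} $M_e$ of $e\in E$ consists of the facts in the $k$ middle segments of $e$ that belong to no junction. The junctions and wires partition $K$.

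\begin{lemma}\label{lem:local}
Every obstruction in $K$ either lies in a single junction, or meets some wire $M_{uv}$ and lies in $J_u\cup M_{uv}\cup J_v$.
\end{lemma}

\begin{proof}
For each fact of the obstruction, choose an arc whose segment contains it, taking an arc of $J_v$ for the facts in $J_v$. Since the obstruction is connected, this gives a connected set of at most $k$ arcs. If it contains a middle arc, it stays on the path of that arc. Otherwise, all its arcs belong to one junction.
\end{proof}

Using the colouring, we identify all left junctions with one linked set $J$, and all right junctions with one linked set $J'$. For an edge $uv$ of colour $i$, these identifications extend to one of $J_u\cup M_{uv}\cup J_v$ with a linked set $J\cup M_i\cup J'$. None of these sets depends on $\cG$.

In what follows, $X$ and $Y$ range over the good subsets of $J$ and $J'$, respectively. We use variables $x$ for $J$, $y$ for $J'$, and $w$ for the wires. Put
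\[
m_i(X,Y)=\sum\bigl\{w^T\mid T\subseteq M_i\text{ and }X\cup T\cup Y\text{ is good}\bigr\}.
\]
By Lemma~\ref{lem:local}, this polynomial has constant term $1$. Moreover, if corresponding facts have the same weight, then
\begin{equation}\label{eq:network}
Z_K=\sum_{(X_u),(Y_v)}\ \prod_{u\text{ left}}x^{X_u}\prod_{v\text{ right}}y^{Y_v}\prod_{uv\in E}m_{i(uv)}(X_u,Y_v),
\end{equation}
where $i(e)$ is the colour of $e$. The dependence that a wire creates between its two ends is measured by
\[
\Delta_i(X,Y)=m_i(X,Y)\,m_i(\emptyset,\emptyset)-m_i(X,\emptyset)\,m_i(\emptyset,Y).
\]
This polynomial has constant term $0$, and it is zero if $X$ or $Y$ is empty.

\begin{lemma}\label{lem:transmit}
For each $i$, there are $X$ and $Y$ such that $\Delta_i(X,Y)$ is not the zero polynomial.
\end{lemma}

\begin{proof}
Otherwise, multiplying by $x^Xy^Y$ and summing over $X$ and $Y$ gives
\[
Z_{J\cup M_i\cup J'}\cdot Z_{M_i}=Z_{J\cup M_i}\cdot Z_{M_i\cup J'}.
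\]
By Lemma~\ref{lem:irreducible}, the first factor on the left is irreducible and involves variables of both $J$ and $J'$. It divides neither factor on the right, a contradiction.
\end{proof}

\subsection{Weak Wires and Perfect Matchings}

We now regard the wires as a padding of the junctions and give them weak values. Each $m_i$ is written as a product plus a small correction, and \eqref{eq:network} is expanded over the set of edges that take the correction. Expansions of this kind are familiar from loop series~\cite{CC06}, where the product parts are chosen so that vertices of degree one contribute nothing. We instead cancel the contribution of isolated vertices.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
\emph{Weights on the wires.} By Lemma~\ref{lem:transmit}, there is a rational vector $t_i$ such that not all $\Delta_i(X,Y)$ become zero under the substitution $w=\eps t_i$. Let $d_i\ge1$ be the least exponent of $\eps$ that occurs in any of them, and let $\nu_i(X,Y)$ be the coefficient of $\eps^{d_i}$. Then $\nu_i$ is not identically zero, and it vanishes if $X$ or $Y$ is empty. Put $d=d_1d_2d_3$.

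For positive integers $s_1,s_2,s_3$, give the wires of colour $i$ the weights $w=(s_i\eps)^{d/d_i}\,t_i$. In the power series ring $\Q[[\eps]]$, let
\[
\lambda_i(X)=m_i(X,\emptyset)\qquad\text{and}\qquad\mu_i(Y)=m_i(\emptyset,Y)/m_i(\emptyset,\emptyset).
\]
Both have constant term $1$, and
\begin{equation}\label{eq:correction}
m_i(X,Y)=\lambda_i(X)\mu_i(Y)+\delta_i(X,Y),\qquad
\delta_i(X,Y)=(s_i\eps)^d\,\nu_i(X,Y)+O(\eps^{d+1}).
\end{equation}

\emph{Weights on the junctions.} Let $P_i(x,y)=\sum_{X,Y}\nu_i(X,Y)\,x^Xy^Y$. For each $i$, choose $Y_i$ such that $\sum_X\nu_i(X,Y_i)\,x^X$ is non-zero. Apply Lemma~\ref{lem:zero} to these three polynomials and some $\beta\in J$, and let $\xi$ be the resulting zero of $Z_J$. The polynomials $P_i(\xi,y)$ are non-zero and have constant term $0$. A second application, with some $\beta'\in J'$, gives a zero $\eta$ of $Z_{J'}$ such that
\[
\kappa_i:=P_i(\xi,\eta)\ne0\qquad(i=1,2,3).
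\]
The points $\xi$ and $\eta$ depend neither on $\cG$ nor on the $s_i$.

Next, consider
\[
V(x)=\sum_Xx^X\lambda_1(X)\lambda_2(X)\lambda_3(X),
\]
which agrees with $Z_J(x)$ modulo $\eps$. If all variables except $x_\beta$ take their values from $\xi$, then $V=V_0+x_\beta V_1$ for power series $V_0$ and $V_1$. The constant term of $V_1$ is $(\partial Z_J/\partial x_\beta)(\xi)\ne0$. We give $\beta$ the weight obtained from $-V_0/V_1$ by dropping all terms of degree at least $d$. The resulting weights on $J$ are polynomials in $\eps$. They reduce to $\xi$ at $\eps=0$, and they make $V$ divisible by $\eps^d$.

In the same way, we get weights on $J'$ that reduce to $\eta$ and make
\[
V'(y)=\sum_Yy^Y\mu_1(Y)\mu_2(Y)\mu_3(Y)
\]
divisible by $\eps^d$.

\emph{The terms of lowest order.} Substitute \eqref{eq:correction} into \eqref{eq:network}, and expand according to the set $S\subseteq E$ of edges that contribute $\delta_i$. Each vertex that is not covered by $S$ contributes a separate factor $V$ or $V'$. If there are $b$ such vertices, the term of $S$ is therefore divisible by $\eps^{d(|S|+b)}$. Since $2|S|+b\ge2n$, we have
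\[
|S|+b\ \ge\ n+b/2 .
\]
Hence $|S|+b\ge n$, with equality exactly if $S$ is a perfect matching.

For a perfect matching $S$, the coefficient of $\eps^{dn}$ is obtained by replacing each $\delta_i$ by $s_i^d\nu_i$, each $\lambda_i$ and $\mu_i$ by $1$, and the junction weights by $\xi$ and $\eta$. The sum then factorises over the edges of $S$. Thus the coefficient of $\eps^{dn}$ in $Z_K$ is
\[
\mathrm{PM}(s_1^d\kappa_1,\,s_2^d\kappa_2,\,s_3^d\kappa_3),\qquad\text{where }\
\mathrm{PM}(z_1,z_2,z_3)=\sum_{S\text{ perfect matching}}\ \prod_{e\in S}z_{i(e)} .
\]

\emph{The reduction.} All weights are polynomials in $\eps$ of bounded degree, computable in polynomial time from $s_1,s_2,s_3$. So $Z_K$ is a polynomial in $\eps$ of degree $O(n)$, and we obtain its coefficients from Lemma~\ref{lem:oracle} by interpolation. Doing this for all $s_1,s_2,s_3\in\{1,\dots,n+1\}$ gives the values of $\mathrm{PM}$ on a grid with $n+1$ distinct points in each coordinate, because $\kappa_i\ne0$. Since $\mathrm{PM}$ has degree at most $n$ in each variable, we can interpolate $\mathrm{PM}(1,1,1)$. This is the number of perfect matchings of $\cG$, and Theorem~\ref{thm:DL} applies.
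\end{proof}

\section{Proof of Tractability for Safe Queries}\label{sec:easy}

The algorithm alternates between conditioning and splitting. As we saw in Section~\ref{sec:examples}, pinned patterns may never disappear. We show that they eventually become confined to an independent part of the database, in which every block has a newly named key element.

\subsection{Bounding the Depth of Conditioning}

The argument is purely combinatorial. A \emph{block of} a family of sets of facts is a block that meets one of its members.

\begin{definition}[Descents]
A \emph{descent} consists of finite sets $C_0\subseteq C_1\subseteq\dots\subseteq C_N$ and families $\Gamma_0,\dots,\Gamma_N$ of non-empty sets of at most $k$ facts, subject to two conditions.
\begin{enumerate}[(D1)]
\item Each $E\in\Gamma_{i+1}$ is $C_i$-loose and is contained in a designated \emph{parent} in $\Gamma_i$.
\item For each $i$, there is a map $a_i$ that assigns to every $C_i$-loose block a non-empty set of its key elements outside $C_i$, and that is constant on the blocks of each $C_i$-loose member of $\Gamma_i$.
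\end{enumerate}
\end{definition}

The descendants of any subfamily of $\Gamma_i$ form a descent again, starting at stage $i$.

\begin{lemma}[Separation]\label{lem:cut}
Consider a descent of length $N=N_w$ in which every block of $\Gamma_0$ has at most $w$ key elements outside $C_0$. Then $\Gamma_N$ has a partition into families $\cL$ and $\cH$ such that
\begin{enumerate}[(1)]
\item all members of $\cL$ are $C_N$-loose,
\item every block of $\cH$ has a key element in $C_N\setminus C_0$, and
\item $\cL$ and $\cH$ have no common block.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $w$. For $w=0$, the family $\Gamma_1$ is empty by (D1).

Let $w\ge1$. A partition $(\cL,\cH)$ of $\Gamma_i$ is a \emph{$j$-cut} if it satisfies (1) and (2) with $i$ in place of $N$, and every common block of $\cL$ and $\cH$ has at most $j$ key elements outside $C_i$. A $0$-cut satisfies (3), because the blocks of $\cL$ are $C_i$-loose. We construct a $w$-cut at stage $k$, and we turn any $j$-cut with $j\ge1$ into a $(j-1)$-cut within $N_{w-1}$ further stages. This yields a $0$-cut at stage $k+wN_{w-1}=N_w$.

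\emph{The first cut.} Let $\cL$ consist of the $C_k$-loose members of $\Gamma_k$, and $\cH$ of the others. Only (2) needs proof. Let $E\in\cH$. By (D1), a child of a $C_i$-pinned member of $\Gamma_i$ is strictly smaller than its parent. This cannot happen $k$ times in a row. So for some $i<k$, the ancestor of $E$ in $\Gamma_i$ is $C_i$-loose. By (D2), some element outside $C_i$ is then a key element of all blocks of $E$. One of these blocks is $C_k$-pinned, so this element belongs to $C_k\setminus C_0$.

\emph{Improving a cut.} Let $(\cL,\cH)$ be a $j$-cut at stage $i$, and put $i'=i+N_{w-1}$. By (2), the blocks of $\cH$ have at most $w-1$ key elements outside $C_i$. The induction hypothesis therefore divides the descendants of $\cH$ at stage $i'$ into families $\cL_1$ and $\cH_1$.

Now consider a descendant of $\cL$ at stage $i'$. The map $a_i$ takes a single value on its blocks. We put the descendant into $\cH_2$ if this value is contained in $C_{i'}$, and into $\cL_2$ otherwise. For both $t=1$ and $t=2$, we now have the following:
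\begin{itemize}
\item the members of $\cL_t$ are $C_{i'}$-loose;
\item every block of $\cH_t$ has a key element in $C_{i'}\setminus C_i$;
\item $\cL_t$ and $\cH_t$ have no common block.
\end{itemize}
For $t=2$, the last point holds because $a_i(B)$ depends only on the block $B$.

The partition $(\cL_1\cup\cL_2,\ \cH_1\cup\cH_2)$ of $\Gamma_{i'}$ satisfies (1) and (2). Let $B$ be a common block of its two sides. Then $B$ is a block of $\cL_1$ and $\cH_2$, or of $\cL_2$ and $\cH_1$. In both cases, it is a common block of $\cL$ and $\cH$, so it has at most $j$ key elements outside $C_i$. At least one of them lies in $C_{i'}$, because $B$ is a block of $\cH_1$ or $\cH_2$. Hence the new partition is a $(j-1)$-cut.
\end{proof}

\subsection{The Evaluation Algorithm}

\begin{proof}[Proof of Proposition~\ref{prop:easy}]
We describe a recursive procedure. Its input is a number $w\le r$, a query $g$ over some set $C$ that is derived from $q$ in at most $(r-w)(2N_r+2)$ steps, and a database $D$ in which every fact has at most $w$ key elements outside $C$. It returns $\Ex_D[g]$. The initial call has $w=r$ and $g=q$. The size of $C$ and of the description of $g$ is always bounded in terms of $q$ and the vocabulary.

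If $w=0$, then $D$ meets a bounded number of blocks, and we enumerate its polynomially many worlds.

Let $w\ge1$. Split $g$, and then, $N_r$ times in succession, apply \eqref{eq:condition} to each summand and split the results. This expresses $\Ex_D[g]$ as a linear combination, with known coefficients, of polynomially many values $\Ex_{D'}[g']$. Here $D'$ arises from $D$ by deleting blocks, and $g'=\chi\cdot h$ is a normal query over some $C'\supseteq C$.

Fix one such term, and let $g_0,\dots,g_{N_r}=g'$ be the normal queries that led to it. They are anchored, because $q$ is safe. The families $\Gamma(g_i)$, with their sets of constants, form a descent: (D1) follows from Lemmas~\ref{lem:split} and~\ref{lem:condition}, and (D2) from Lemma~\ref{lem:anchor}. No block has more than $r$ key elements, so Lemma~\ref{lem:cut} yields a partition $(\cL,\cH)$ of $\Gamma(g')$.

List the members of $\Gamma(g')$ that are contained in $D'$. They have at most $k$ facts, so this takes polynomial time. Form the graph on the blocks that meet these members, joining two blocks if they meet a common member. Let $D_0$ be the restriction of $D'$ to those components that meet a $C'$-pinned member. Let $D_1,\dots,D_t$ be its restrictions to the other components.

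Every listed member lies in exactly one $D_j$, and the pinned ones lie in $D_0$. So for every world $W\subseteq D'$,
\[
g'(W)=g'(W\cap D_0)\cdot\prod_{j=1}^t\chi(W\cap D_j).
\]
Different $D_j$ have no block in common, and therefore
\[
\Ex_{D'}[g']=\Ex_{D_0}[g']\cdot\prod_{j=1}^t\Ex_{D_j}[\chi].
\]

All factors can be computed by recursive calls with parameter $w-1$. For $D_0$, note that the pinned members belong to $\cH$. Since $\cL$ and $\cH$ share no block, all blocks of $D_0$ are blocks of $\cH$. So each of them has a key element in $C'\setminus C$, and at most $w-1$ key elements outside $C'$.

For $j\ge1$, the blocks of $D_j$ are connected by loose members. By Lemma~\ref{lem:anchor}, they have a common key element $a\notin C'$. We apply a projecting step and regard $\chi$ as a query over $C'\cup\{a\}$. Again, at most $w-1$ key elements of each block are free. In both cases, the derivation has grown by at most $2N_r+2$ steps.

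The recursion has depth at most $r$. Each call makes polynomially many further calls, and combines their results in one sum of products. Hence the running time and the bit length of all numbers are polynomial in the size of the input.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Negation and a Third Truth Value}\label{sec:three}

Padding relies on the fact that a block may contribute nothing. For a Boolean atom that occurs both positively and negatively, there is no such neutral state. As in~\cite{BDGP26}, a third truth value provides one.

Let $\cS_3$ be the chain $0<\frac12<1$. An \emph{$\cS_3$-interpretation} $\pi$ on a finite non-empty universe assigns values in $\cS_3$ to all instantiated literals, such that exactly one of any two complementary literals has value $0$. The value $\pi\llbracket\psi\rrbracket$ of a sentence in negation normal form is obtained by reading $\vee$ and $\exists$ as maximum, and $\wedge$ and $\forall$ as minimum. A sentence is \emph{preserved under extensions} if its value on a subinterpretation never exceeds its value on the whole interpretation.

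\begin{theorem}[\cite{BDGP26}]\label{thm:BDGP}
A first-order sentence is preserved under extensions of finite $\cS_3$-interpretations exactly if some existential sentence has the same value on all of them.
\end{theorem}

A \emph{random $\cS_3$-interpretation} is given by a universe and, independently for each atom $\alpha$, a rational distribution on the four possible pairs $(\pi(\alpha),\pi(\neg\alpha))$.

\begin{corollary}\label{cor:three}
Let $\psi$ be an equality-free first-order sentence that is preserved under extensions of finite $\cS_3$-interpretations. Computing the probability that $\pi\llbracket\psi\rrbracket=1$ in a given random $\cS_3$-interpretation is in $\FP$ or $\SP$-hard.
\end{corollary}

\begin{proof}
Encode $\pi$ by the world
\[
W_\pi=\{R(\bar a;1)\mid\pi(R\bar a)=1\}\cup\{R(\bar a;0)\mid\pi(\neg R\bar a)=1\}.
\]
By induction on formulae, on a fixed universe the property of having value $1$ depends only on $W_\pi$ and is monotone in it.

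Suppose that $\pi\llbracket\psi\rrbracket=1$ and that a map $f$ between the universes, applied to keys, sends $W_\pi$ into $W_{\pi'}$. By monotonicity, $\psi$ has value $1$ in the pullback of $\pi'$ along $f$. Since $\psi$ is equality-free, it has the same value in the restriction of $\pi'$ to the image of $f$. Preservation under extensions gives $\pi'\llbracket\psi\rrbracket=1$.

By Theorem~\ref{thm:BDGP}, there is an $m$ such that $\psi$ has value $1$ exactly if it has value $1$ in a subinterpretation with at most $m$ elements. Turn the worlds of these finitely many small interpretations into conjunctive queries by replacing their key elements with variables, and let $q$ be their union. Then $\pi\llbracket\psi\rrbracket=1$ if, and only if, $W_\pi$ satisfies $q$. Facts with a value other than $0$ and $1$ are irrelevant for $q$. So our problem is equivalent to $\PQE(q)$, and Theorem~\ref{thm:main} applies.
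\end{proof}

\section{Conclusion}

We have shown that the dichotomy for unions of conjunctive queries extends from tuple-independent to block-independent databases. Hardness has a single source, a class of blocks that are tied together by forbidden patterns but share no free key element. Weak padding turns any such class into a counter for perfect matchings. If no such class arises, then splitting, conditioning and projecting evaluate the query in polynomial time.

Several neighbouring questions are not settled by our results. Our reduction chooses the probability of each fact freely, so it does not classify the counting of repairs with composite keys, or evaluation in the presence of deterministic relations. The proof of Proposition~\ref{prop:hard} only needs obstructions that are connected, of bounded size and closed under renaming, which suggests that it can also be used for queries with disequalities. The missing part there is a counterpart of Lemma~\ref{lem:cut}. Finally, Corollary~\ref{cor:three} depends on the third truth value, and we do not know whether the dichotomy holds for existential sentences with negation on two-valued data.

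\end{document}
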